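\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}

\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bP{\mathbb{P}}
\def\bT{\mathbb{T}}
\def\e{\epsilon}
\def\p{\partial}
\def\ii{\mathrm{i}}
\def\one{\mathbf{1}}
\def\ft{\mathfrak{t}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\oM{\overline{M}}
\def\oP{\overline{P}}
\def\Sym{\operatorname{Sym}}

\title[Instanton counting with adjoint matter]
{Instanton counting with adjoint matter for all simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple complex group. We define its instanton partition function with an adjoint hypermultiplet of mass $m$ by means of Chern--Schwartz--MacPherson classes on Uhlenbeck spaces. We show that the version with a Borel reduction along a line is uniquely determined by one degree two relation, the non-stationary twisted elliptic Calogero--Moser equation. This extends to all $G$ a theorem of Negu\c{t} for $SL_N$. We deduce Nekrasov's conjecture for this theory, and then the S-duality between the prepotentials of $G$ and its Langlands dual, both to all orders in $m$.
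\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple simply connected complex group, $T\subset B$ a maximal torus and a Borel subgroup, and $\ft=\operatorname{Lie}T$. Let $M_n$ be the moduli space of $G$-bundles on $\bP^1\times\bP^1$ with instanton number $n$, trivialized along the lines $z_1=\infty$ and $z_2=\infty$. It is a smooth dense open subset of the Uhlenbeck space $\oM_n$ of \cite{BFG}. The torus $\bT=T\times(\bC^*)^2$ acts on $\oM_n$ with one fixed point. We write $(a,\e_1,\e_2)$ for an element of its Lie algebra.

Nekrasov \cite{Nek} conjectured that the equivariant volumes of these spaces compute the Seiberg--Witten prepotential, which is given by the periods of the periodic Toda lattice. This was proved for $SL_N$ in \cite{NY}, \cite{NO} and for all $G$ in \cite{BE}. In the theory with an adjoint hypermultiplet of mass $m$, called $\mathcal N=2^*$, the volume is replaced by the integral of the Chern polynomial of the tangent bundle. The Toda lattice is then expected to be replaced by the elliptic Calogero--Moser system \cite{DW}, twisted if $G$ is not simply laced \cite{DP}.

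For $SL_N$ one can integrate over smooth moduli spaces of sheaves. In that case the conjecture is a theorem of Nekrasov and Okounkov \cite{NO}, and Negu\c{t} \cite{Ng1}, \cite{Ng2} obtained the quantum Calogero--Moser equation from Laumon spaces, as Braverman had conjectured. For other groups such resolutions are not available, and even the definition of partition functions with matter is among the open problems of \cite{BFN}. Here we give a definition in the adjoint case and prove the conjecture for every $G$.

Our plan has a parallel in Mare \cite{Ma}. He shows that a deformation of the cohomology of the flag manifold, with one parameter for each node of the affine Dynkin diagram, is forced by flatness and a single degree two relation, the periodic Toda Hamiltonian. He then proves a hidden symmetry by checking that the transformed object satisfies the same conditions. We establish a degree two relation with adjoint matter, and we use uniqueness in the same way to prove two hidden symmetries.

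We now give the definitions. Let $\varphi$ be an invariant constructible function on a $\bT$-variety $Y$ with complete fixed locus. Let $c_j(\varphi)$ be the component of dimension $j$ of its equivariant Chern--Schwartz--MacPherson class \cite{Oh}, and set
$$\chi_m(\varphi):=\sum_j m^j\int_Y c_j(\varphi)\ \in\ \bQ(a,\e_1,\e_2)[m],$$
the integral being defined by localization. If $Y$ is smooth, $\chi_m(\one_Y)$ is the integral of the Chern polynomial $\prod(m+w_j)$ of the tangent bundle. The {\it partition function} is
$$Z:=\sum_{n\ge0}Z_nQ^n,\qquad Z_n:=\chi_m(\one_{M_n})\ \text{ computed on }\oM_n.$$

We call positive the roots of $\mathfrak g/\mathfrak b$. Let $\Lambda\subset\ft$ be the coroot lattice, $(\ ,\ )$ the invariant form for which short coroots have square length $2$, and $\Lambda^*\subset\ft$ the dual lattice. Set $c_\alpha:=(\alpha^\vee,\alpha^\vee)/2$, and let $r\in\{1,2,3\}$ be the largest $c_\alpha$. A real affine root is a linear function $\beta=\alpha(a)+k\e_2$, with $\alpha$ a root and $k\in\bZ$. We set $c_\beta:=c_\alpha$ and
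$$\beta^\vee:=\alpha^\vee+kc_\alpha\delta\in\Lambda\oplus\bZ\delta.$$
The simple affine roots are $\alpha_0=\e_2-\theta,\alpha_1,\ldots,\alpha_l$, where $\theta$ is the highest root. For $d=\bar d+d_0\delta\in\Lambda\oplus\bZ\delta$ and $x\in\ft$ we write
$$q^d:=e^{(x,\bar d)}Q^{d_0},\qquad Q=e^t,\qquad t=2\pi\ii\tau,\qquad q_i:=q^{\alpha_i^\vee}.$$

Let $P_d$ be the space of bundles in $M_{d_0}$ with a $B$-reduction of degree $\bar d$ on the line $z_2=0$, standard at $z_1=\infty$. It is non-empty when $d\ge0$, that is, when $d=\sum d_i\alpha_i^\vee$ with all $d_i\geq 0$. It has an Uhlenbeck space $\oP_d$, and we set
$$\Psi:=\sum_{d\ge0}\Psi_dq^d,\qquad \Psi_d:=\chi_m(\one_{P_d})\ \text{ computed on }\oP_d.$$
The twisted elliptic Calogero--Moser Hamiltonian is $H(p,x)=\frac12(p,p)-m^2V(x)$, where
\begin{equation}\label{pot}
V:=\sum_{\beta>0\ \rm real}\frac{c_\beta\, q^{\beta^\vee}}{(1-q^{\beta^\vee})^2}
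=\sum_{\alpha>0}c_\alpha\Big(\wp\big((x,\alpha^\vee);c_\alpha\tau\big)-\frac{E_2(c_\alpha\tau)}{12}\Big).
\end{equation}
Here $\wp(\,\cdot\,;\tau)$ has periods $2\pi\ii$ and $2\pi\ii\tau$, and $E_2$ is the Eisenstein series. We denote by $\nabla$ and $\Delta$ the gradient and the Laplacian in $x$.

\begin{theorem}\label{first}
For every $G$, the series $\Psi$ is the unique power series in $q_0,\ldots,q_l$ with constant term $1$ such that
\begin{equation}\label{cm}
\Big(\e_1\e_2\,\p_t+\e_1(a,\nabla)+\frac{\e_1^2}{2}\Delta\Big)\Psi=m(m+\e_1)\,V\,\Psi .
\end{equation}
\end{theorem}

The second theorem is Nekrasov's conjecture. Let $\Omega$ be the complement of the poles of $V$ in $\{(x,t)\mid\operatorname{Re}t<0\}$. The one-loop term is built from
$$\Phi(u):=m^2\log u-\sum_{k\ge2}\frac{m^{2k}\,u^{2-2k}}{k(2k-1)(2k-2)}.$$

\begin{theorem}\label{second}
{\rm(a)} For general $a$, the coefficients of $\e_1\e_2\log Z$ are regular at $\e_1=\e_2=0$. Let $F$ be the value of this series there, and set
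$$\cF:=\frac t2(a,a)+\sum_{\alpha>0}\Phi(\alpha(a))-F.$$

{\rm(b)} $F$ is a power series in $m^2$ whose coefficients converge for $|Q|<1$. There is a series $\cS=(a,x)+\sum_{k\ge1}m^{2k}S_k$, with all $S_k$ holomorphic on $\Omega$, such that
\begin{itemize}
\item[(i)] $H(\nabla\cS,x)=\p_t\cF$,
\item[(ii)] $\cS(x+2\pi\ii\xi)-\cS(x)=2\pi\ii\,(a,\xi)$ for all $\xi\in\Lambda^*$,
\item[(iii)] $\cS(x+2\pi\ii\tau\mu)-\cS(x)=(\p\cF/\p a,\mu)$ for all $\mu\in\Lambda$.
\end{itemize}
The gradient $\nabla\cS$ is uniquely determined by {\rm(ii)} and by the condition that $H(\nabla\cS,x)$ does not depend on $x$.
\end{theorem}

Thus $p=\nabla\cS$ is the Liouville torus of $H$ with $A$-periods $a$, and its $B$-periods are $\p\cF/\p a$. These are the properties that define the Seiberg--Witten prepotential.

Finally, let $\cF^\vee$ be the function attached to the simply connected group with the dual root system. We identify its Cartan subalgebra isometrically with $\ft$, so that its coroots are the vectors $\sqrt r\,\alpha^\vee/c_\alpha$.

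\begin{theorem}\label{third}
Set $a'=\frac{\sqrt r}{2\pi\ii}\,\frac{\p\cF}{\p a}(a,\tau)$. Then, as power series in $m^2$,
$$\frac{\sqrt r}{2\pi\ii}\,\frac{\p\cF^\vee}{\p a}\Big(a',-\frac1{r\tau}\Big)=-a.$$
\end{theorem}

In other words, $\cF$ and $\cF^\vee$ are related by a Legendre transform. This form of S-duality was postulated for all groups in \cite{BFFLM}, and tested there against low instanton numbers for the classical groups.

\medskip
\noindent{\bf Remarks.}
1. For $SL_N$, the series $Z$ is Nekrasov's, up to a factor independent of $a$. Indeed, a point of $\oM_n$ is a bundle together with a $0$-cycle on $\bC^2$, and the Euler characteristic of the fibre of the Gieseker resolution depends only on the cycle. The assertion follows from the properties of $\chi_m$ listed in Section \ref{three}. In the same way, for any $G$, replacing $\one_{M_n}$ by the stalk Euler characteristic of the intersection cohomology sheaf, computed in \cite{BFG}, changes $Z$ by a factor independent of $a$.

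2. The leading coefficient of $\Psi_d$ in $m$ is the equivariant volume of $\oP_d$. If we replace $q_i$ by $q_i/m^2$ and let $m\to\infty$, then (\ref{cm}) becomes Braverman's non-stationary Toda equation \cite{Br}. In type $A$ the corresponding classical Hamiltonian is the degree two relation of \cite{Ma}. If instead we set one $q_k$ to zero, we obtain the trigonometric system of the affine diagram with the node $k$ removed. For $k=0$ this extends \cite{Ng1} to all $G$. A related $K$-theoretic conjecture is made in \cite{BFS}. For simply laced $G$, equation (\ref{cm}) was studied in \cite{EK}.

3. Theorems \ref{second} and \ref{third} are exact in $\tau$ and formal in $m$. We do not treat convergence for fixed $m$ (see \cite{LF} for unitary groups). Nor do we compare $Z$ with the contour integrals used for orthogonal and symplectic groups.

\medskip
Section \ref{two} contains the uniqueness statements, and Section \ref{three} proves that $\Psi$ satisfies (\ref{cm}). Section \ref{four} passes from $\Psi$ to $Z$, and Section \ref{five} derives the two symmetries. The last section works out the first terms for $Sp_4$.

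\section{Uniqueness of the series $\Psi$}\label{two}

Write $V=\sum V_\gamma q^\gamma$. Then $V_{j\beta^\vee}=jc_\beta$ for $j\ge1$ and $\beta>0$ real, and all other $V_\gamma$ vanish. Set
$$\lambda_d:=(a,\bar d)+d_0\e_2+\tfrac12(\bar d,\bar d)\e_1 .$$
In particular,
\begin{equation}\label{lam}
\lambda_{j\beta^\vee}=jc_\beta(\beta+j\e_1).
\end{equation}
Equation (\ref{cm}) is equivalent to
\begin{equation}\label{rec}
\e_1\lambda_d\Psi_d=m(m+\e_1)\sum_{\gamma>0}V_\gamma\Psi_{d-\gamma}.
\end{equation}

\begin{proposition}\label{uniq}
{\rm(a)} Equation (\ref{cm}) has exactly one power series solution with constant term $1$. Fix $i$. Every solution which is a power series in the $q_j$, $j\ne i$, with coefficients Laurent series in $q_i$, is a constant multiple of it.

{\rm(b)} The logarithm of this solution has the form
$$\frac{F^\e}{\e_1\e_2}+\frac{S^\e}{\e_1},$$
where $F^\e$ is a series in $Q$ and $S^\e$ involves only monomials $q^d$ with $\bar d\neq0$. The coefficients of $F^\e$ and $S^\e$ are polynomials in $m(m+\e_1)$ and in the $1/\lambda_d$ with $\bar d\ne0$.
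\end{proposition}

\begin{proof}
(a) Since $\lambda_d\ne0$ for $d\ne0$, equation (\ref{rec}) defines a solution recursively. A non-zero solution in the larger class has a minimal exponent $d$, and (\ref{rec}) forces $d=0$. So such a solution is determined by its constant term.

(b) We argue as in \cite{BE}. In terms of the logarithm, the equation reads
$$\p_tF^\e+\Big(\e_2\p_t+(a,\nabla)+\frac{\e_1}2\Delta\Big)S^\e=m(m+\e_1)V-\frac12(\nabla S^\e,\nabla S^\e).$$
The coefficient of $q^d$ on the left is $\lambda_dS^\e_d$ if $\bar d\ne0$, and $d_0F^\e_d$ otherwise. On the right only smaller exponents of $S^\e$ occur. The assertion follows by induction.
\end{proof}

We can therefore set $\e_1=\e_2=0$. Then $F^\e$ and $S^\e$ become series $\sum_{k\geq 1} m^{2k}F_k$ and $S=\sum_{k\geq 1} m^{2k}S_k$, where
\begin{equation}\label{hj}
\p_tF_k+(a,\nabla)S_k=\delta_{k1}V-\frac12\sum_{0<j<k}(\nabla S_j,\nabla S_{k-j}).
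\end{equation}
Each coefficient of $S_k$ is a linear combination of products of $2k-1$ factors $1/(a,\bar d)$.

We also need an analytic version. Let $\cT\subset\Omega$ be the set where all $|q_i|<1$. For fixed $t$, its slice $\cT_t$ is a tube over an alcove. Call $a$ {\it general} if $(a,\mu)\ne0$ for all non-zero $\mu\in\Lambda$.

\begin{proposition}\label{uniqhj}
Let $L\subset\Lambda^*$ have finite index, and let $a$ be a power series in $m^2$ with general constant term. Up to additive constants, there is at most one series $U=\sum_{k\ge1}m^{2k}U_k$ of $2\pi\ii L$-periodic holomorphic functions on $\cT_t$ such that $H(a+\nabla U,x)$ does not depend on $x$.
\end{proposition}

\begin{proof}
Let $D$ be the first non-constant coefficient of the difference of two solutions. Then $(a|_{m=0},\nabla)D$ is constant. Hence all non-constant Fourier coefficients of $D$ vanish, a contradiction.
\end{proof}

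\section{Proof of the degree two relation}\label{three}

We use the following properties of $\chi_m$ (see \cite{Oh}, \cite{Al}, \cite{We}). It is additive, multiplicative for products, and preserved by proper equivariant push-forward of constructible functions. If $Y$ is smooth and $D$ is an invariant simple normal crossing divisor, then $\chi_m(\one_{Y\setminus D})$ is the integral of the Chern polynomial of $T_Y(-\log D)$. The contribution of an isolated fixed point is unchanged by equivariant \'etale maps. Finally, the localization theorem gives:
\begin{itemize}
\item[$(*)$] the poles of $\chi_m(\varphi)$ lie on hyperplanes $\lambda=0$, where $\lambda$ is a character such that the fixed locus of the subtorus $(\ker\lambda)^\circ$ is not complete.
\end{itemize}

The next statement is an equivariant form of Verdier's specialization \cite{Ve}, combined with A'Campo's formula \cite{AC}.

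\begin{proposition}\label{milnor}
Let $U\subset Y$ be smooth, open, dense and invariant. Let $g$ be a nowhere vanishing equivariant map from $U$ to the line of weight $\lambda$, which is regular on the normalization of $Y$. For $y\in Y$ let $\psi_g(y)$ be the Euler characteristic of $U\cap B_y\cap g^{-1}(\eta)$, where $B_y$ is a small ball around $y$ and $\eta\neq0$ is much smaller.

{\rm(a)} We have $\lambda\,\chi_m(\one_U)=m\,\chi_m(\psi_g)$.

{\rm(b)} The number $\psi_g(y)$ depends only on the analytic germ of $(Y,U)$ at $y$ and on the divisor of $g$ on its normalization.

{\rm(c)} Suppose that $(Y,U)=\prod(Y_j,U_j)$, $g=\prod g_j$ and $y=(y_j)$. If $y_j\notin U_j$ for at least two indices, then $\psi_g(y)=0$. If this holds for exactly one index $j$, then $\psi_g(y)=\psi_{g_j}(y_j)$.
\end{proposition}

\begin{proof}
Take an equivariant resolution $\rho:\tilde Y\to Y$, an isomorphism over $U$, such that $D=\tilde Y\setminus U$ is a simple normal crossing divisor. Write $\operatorname{div}g=\sum n_kD_k$, and let $D_k^\circ$ be the set of points lying on $D_k$ and on no other component. At a point lying on $s$ components, the local Milnor fibre in $U$ is empty or homotopy equivalent to a union of tori of dimension $s-1$. Nearby cycles commute with proper push-forward, so
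$$\psi_g=\rho_*\sum_k n_k\one_{D_k^\circ}.$$
This gives (b). It also gives (c), by using a product of resolutions.

For (a), note that $\lambda[\tilde Y]=\sum n_k[D_k]$ in equivariant homology. The restriction of $T_{\tilde Y}(-\log D)$ to $D_k$ is an extension of the logarithmic tangent bundle of $D_k$ by an equivariantly trivial line bundle. So its Chern polynomial has integral $m\,\chi_m(\one_{D_k^\circ})$.
\end{proof}

Let $X$ be the Kashiwara flag scheme. It classifies $G$-bundles on the $z_2$-line $\bP^1$ with a formal trivialization at $\infty$ and a $B$-reduction at $0$. Let $o$ be its base point. The exponential map identifies the big cell around $o$ with the product of the positive affine root spaces. The complement of this cell is the union of $l+1$ Schubert divisors. The space $P_d$ consists of the maps $f:\bP^1\to X$ of degree $d$ with $f(\infty)=o$.

For a bundle on $\bP^1\times\bP^1$, let $\varpi$ be the divisor of the values of $z_2$ for which it is non-trivial on the horizontal line. Away from these lines, the trivialization at $z_1=\infty$ extends canonically. We recall what we need from \cite[Sections 2, 4, 6, 7, 9, 10]{BFG}. All schemes carry their reduced structure, and $h$ is the dual Coxeter number.

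\begin{theorem}\label{bfg}{\rm(\cite{BFG})}
{\rm(a)} $\oM_n$ and $\oP_d$ are irreducible affine varieties of dimensions $2hn$ and $2\sum d_i$, and $P_d$ is smooth. The group $G\times GL_2$ acts on $\oM_n$. The variety $\oP_d$ is the closure of $P_d$, embedded by $(f,\varpi)$, in the product of the scheme of based quasi-maps $\bP^1\to X$ with $\Sym^{d_0}\bC$.

{\rm(b)} A point of $\oP_d$ is a map $f\in P_{d'}$ together with a {\rm defect}. The defect consists of a divisor $\sum\gamma_j[w_j]$ on the $z_1$-line $\bC$, with $\gamma_j>0$, and an effective $0$-cycle $\zeta$ on $\bC\times\bC^*$, such that $d=d'+\sum\gamma_j+(\deg\zeta)\delta$. The underlying quasi-map is $f$ with defect $\sum\gamma_j[w_j]+\delta\, z_1(\zeta)$, and
$$\varpi=\varpi(f)+\sum(\gamma_j)_0[0]+z_2(\zeta).$$
A point of $\oM_n$ is a bundle in $M_{n'}$ with a cycle of degree $n-n'$ on $\bC^2$. In both cases, adding defects is given by finite morphisms.

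{\rm(c)} Let $\pi:\oP_d\to\prod_i\Sym^{d_i}\bC$ be the pull-back of the Schubert divisors by the quasi-map. After base change of $\pi$ to pairs of disjoint divisors, $\oP_{d'+d''}$ and $\oP_{d'}\times\oP_{d''}$ become isomorphic.

{\rm(d)} After base change of $\varpi$ to pairs of disjoint divisors, $\oM_{n'+n}$ and $\oM_{n'}\times\oM_n$ become isomorphic. So do $\oP_{d+n\delta}$ and $\oP_d\times\oM_n$, if the second divisor avoids $0$. On bundles, these isomorphisms are given by gluing along the canonical trivializations.

The isomorphisms in {\rm(c)} and {\rm(d)} are equivariant and preserve defects.
\end{theorem}

By (a), a cocharacter on which $\e_1$ and all $\alpha_i$ are positive contracts $\oP_d$ to its {\it vertex}, the constant map with defect $d[0]$. By (b), the divisors in $\oP_d\setminus P_d$ are the closures $\p_i$ of the loci with defect $\alpha_i^\vee[w]$, while $\oM_n\setminus M_n$ has codimension at least $2$. The space $\oP_{\alpha_i^\vee}$ is a plane with coordinates $(w,b)$, which describe the map $\exp(b\,e_{\alpha_i}/(z_1-w))\,o$.

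\medskip
\noindent{\it Proof of Theorem \ref{first}.}
We apply Proposition \ref{milnor} to an equation of the boundary divisors. Such an equation was introduced in \cite[Section 11]{BFG}, and it is used in \cite{BF} to obtain Toda recursions. We recall its construction.

\smallskip
\noindent{\it Claim 1.} There is a nowhere vanishing function $\Theta_d$ on $P_d$, of weight $2h\lambda_d$, which vanishes to order $2hc_{\alpha_i}$ along $\p_i$.

On $P_d\times\bC$, take the inverse determinant of the cohomology of the adjoint bundle, twisted by $\mathcal O(-\infty)$, along the horizontal lines. Its canonical section has divisor $2h\varpi$. Dividing the section by the $2h$-th power of the monic equation of $\varpi$ gives a trivialization.

At $z_2=0$ there is a second trivialization. The reduction filters the adjoint bundle, with quotients $\ft\otimes\mathcal O$ and the line bundles $\mathcal O(\alpha(\bar d))$, which are trivialized at $\infty$. If $k=\alpha(\bar d)$, the determinant of the cohomology of $\mathcal O(k)(-\infty)$ is a constant line of weight $k\alpha(a)+\frac12k(k+1)\e_1$. The sum of these weights over all roots is $2h(\lambda_d-d_0\e_2)$. The ratio of the two trivializations is therefore a nowhere vanishing function $\Theta_d$ of weight $2h\lambda_d$.

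Over configurations of distinct points, Theorem \ref{bfg}(c) identifies $\oP_d$, up to ordering the points, with an open subset of a product of planes $(w,b)$. There $\Theta_d$ is a function of the $w$'s times a monomial in the $b$'s. By symmetry, the exponent of $b$ depends only on its index $i$. At $\e_1=0$ the weight of $b$ is $\alpha_i$, and $\lambda_d=\sum d_ic_{\alpha_i}\alpha_i$. So the exponent is $2hc_{\alpha_i}$, and the claim follows.

In particular, $\Theta_d$ is regular on the normalization of $\oP_d$. Set $\psi_d:=\psi_{\Theta_d}$.

\smallskip
\noindent{\it Claim 2.} For $\gamma>0$, the value of $\psi_\gamma$ at the vertex is $2hV_\gamma$.

Because of the contracting action, this value is the Euler characteristic of $\Theta_\gamma^{-1}(1)\subset P_\gamma$. It equals the Euler characteristic of the fixed locus of $\bT'=(\ker\lambda_\gamma)^\circ$ in this fibre. Near $z_1=\infty$, any $f\in P_\gamma$ has an expansion
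\begin{equation}\label{exp}
f=\exp\Big(\sum_{\beta>0,\ j\ge1}f_{\beta,j}\,z_1^{-j}\Big)o,
\end{equation}
where $\beta$ runs over the real and imaginary affine roots, and $f_{\beta,j}$ has weight $\beta+j\e_1$. If $f$ is fixed by $\bT'$, the weight of each non-zero $f_{\beta,j}$ is proportional to $\lambda_\gamma$.

If $\bar\gamma=0$, no such weight exists, so there are no fixed points. If $\bar\gamma\ne0$, at most one pair $(\beta,j)$ qualifies, and $\beta$ is real. Then $f=\exp(b\,e_\beta z_1^{-j})o$ is a $j$-fold cover of a curve of degree $\beta^\vee$, so $\gamma=j\beta^\vee$. Conversely, for this $\gamma$, equation (\ref{lam}) shows that the fixed locus is $\{b\in\bC^*\}$. It also shows that $\Theta_\gamma$ restricts to a multiple of $b^{2hjc_\beta}$. This takes the value $1$ at $2hjc_\beta$ points.

\smallskip
\noindent{\it Claim 3.} If the defect of $y\in\oP_d$ is a single term $\gamma[w]$, with $\zeta=0$, then $\psi_d(y)=2hV_\gamma$. At all other points $\psi_d$ vanishes.

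Let $f$ be the map underlying $y$, and let $w_1,\ldots,w_s$ be the points where its quasi-map has a defect. We first arrange that all $f(w_j)$ lie in the big cell.

Let $\Gamma$ be the group generated by the root subgroups of $-\alpha_0,\ldots,-\alpha_l$. It fixes $o$, and it acts on $X$ by regluing bundles at $z_2=\infty$, so it does not change $\varpi$. By Theorem \ref{bfg}(a) it acts on $\oP_d$. It preserves the defect of the quasi-map. By (b), it therefore preserves the condition $\zeta=0$ and each $\p_i$. By Proposition \ref{milnor}(b) it preserves $\psi_d$.

A point of $X$ determines, up to scalar, a non-zero functional on each fundamental integrable module. It lies in the big cell when these functionals do not vanish on the generating extremal vectors. The $\Gamma$-orbit of such a vector spans the module, and $\Gamma$ is an increasing union of images of affine spaces. So some element of $\Gamma$ moves all $f(w_j)$ into the big cell.

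Now $\pi(f)$ is disjoint from the $w_j$. Theorem \ref{bfg}(c) writes the germ of $\oP_d$ at $y$ as a product of a germ without defect and one germ for each $w_j$. The latter is taken at a point with constant underlying map. By (d), it splits further into a germ of some $\oP_\gamma$ at the point with defect $\gamma[w_j]$, and a germ of some $\oM_n$ at a point with defect of degree $n$. Here $\gamma$ or $n$ may be zero.

By Claim 1, the function $\Theta_d$ has the same divisor as the product of the functions $\Theta_\gamma$ of the factors, where we take the function $1$ on each $\oM_n$. A translation moves $\gamma[w_j]$ to the vertex. The claim now follows from Proposition \ref{milnor}(b), (c) and Claim 2.

\smallskip
Let $\iota_\gamma:\oP_{d-\gamma}\times\bC\to\oP_d$ be the finite map which adds the defect $\gamma[w]$. Claim 3 says that
$$\psi_d=2h\sum_{\gamma>0}V_\gamma\,\iota_{\gamma*}\one_{P_{d-\gamma}\times\bC}.$$
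Since $\chi_m(\one_\bC)=(m+\e_1)/\e_1$, Proposition \ref{milnor}(a) gives (\ref{rec}). Uniqueness is Proposition \ref{uniq}(a).
\hfill$\square$

\section{Regularity of the prepotential}\label{four}

To compare $Z$ with $\Psi$, we place them at the two poles of a projective line. Gluing local partition functions along a compact space is an idea familiar from \cite{Nek2} and \cite{NY}.

\begin{proposition}\label{reg}
Theorem \ref{second}{\rm(a)} holds. Moreover, $\e_1\e_2\log Z$ and $F^\e$ agree at $\e_2=0$. In particular, $F=\sum m^{2k}F_k$.
\end{proposition}

\begin{proof}
Let $M'_n\subset\oM{}'_n$ be the copy of $M_n\subset\oM_n$ obtained by $z_2\mapsto1/z_2$. Thus $M'_n$ classifies bundles which are trivialized along $z_1=\infty$ and trivial on $z_2=0$. A bundle on $\bP^1$ with a $B$-reduction of degree $0$ is trivial, and the reduction is constant. So $P_{n\delta}$ is the open subset of $M'_n$ where $\varpi$ avoids $\infty$.

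We extend $\varpi:M'_n\to\Sym^n\bP^1$ to an affine morphism $Y_n\to\Sym^n\bP^1$. The base has an \'etale cover by the spaces of pairs $(J',J'')$ of disjoint divisors of degrees $n'+n''=n$, with $\infty\notin J'$ and $0\notin J''$. Over such a chart, gluing identifies $M'_n$ with the corresponding open part of $P_{n'\delta}\times M'_{n''}$. We extend it by the corresponding part of the normalization of $\oP_{n'\delta}\times\oM{}'_{n''}$.

On the overlap of two charts, the divisor splits into four disjoint pieces. By Theorem \ref{bfg}(d), both extensions split accordingly. They visibly agree on the two pieces which stay on the same side. The other two pieces lie in $\bC^*$. For these, both extensions are normal, affine over the base, and add a set of codimension at least $2$ to the same space of bundles, so they agree as well. The extensions thus define a single sheaf of subalgebras of $\varpi_*\mathcal O_{M'_n}$. Let $Y_n$ be its relative spectrum.

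The torus $\bT$ has one fixed point in $Y_n$ over each divisor $n'[0]+n''[\infty]$. Hence
\begin{equation}\label{glue}
\sum_nQ^n\chi_m(\one_{M'_n})=\Big(\sum_n\Psi_{n\delta}Q^n\Big)\,Z(a,\e_1,-\e_2),
\end{equation}
where the left side is computed on the $Y_n$.

A point of $\oP_{n\delta}$ or $\oM_n$ fixed by $\ker\e_2$ has trivial bundle, and its defect lies on the line $z_1=0$. By Theorem \ref{bfg}(a), (b), these fixed loci are finite over $\Sym^n\bC$. So the fixed locus of $\ker\e_2$ in $Y_n$ is finite over $\Sym^n\bP^1$, hence complete. By $(*)$, the series (\ref{glue}) is regular along $\e_2=0$.

By Proposition \ref{uniq}(b), the first factor on the right of (\ref{glue}) is $\exp(F^\e/\e_1\e_2)$ times a series which is regular along $\e_2=0$ and has constant term $1$. Taking logarithms, we see that $\e_1\e_2\log Z$ is regular along $\e_2=0$ and agrees there with $F^\e$.

Since $Z$ is symmetric in $\e_1$ and $\e_2$, the series $\e_1\e_2\log Z$ is also regular along $\e_1=0$. Finally, let $\lambda=j\e_1+k\e_2$ with $jk\ne0$. A bundle in $M_{n'}$ fixed by $T$ reduces to $T$, so it is trivial. A cycle fixed by $(\ker\lambda)^\circ$ is supported at the origin. By $(*)$, there is no pole along $\lambda=0$. Thus no polar hyperplane of $\e_1\e_2\log Z$ contains $\{\e_1=\e_2=0\}$.
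\end{proof}

At $\e_2=0$, the series $\exp\big(((a,x)+S^\e)/\e_1\big)$ is an eigenfunction of $\frac12\e_1^2\Delta-m(m+\e_1)V$. By the proposition, its eigenvalue is
$$\tfrac12(a,a)-\p_t\big(\e_1\e_2\log Z\big)\big|_{\e_2=0}.$$
This is the eigenvalue formula of Nekrasov and Shatashvili \cite{NS}, as an identity of formal series, for every $G$.

\section{Periods and S-duality}\label{five}

The affine Weyl group acts on the pairs $(a,\e_2)$. The reflection in $\beta=\alpha+k\e_2$ is $(a,\e_2)\mapsto(a-\beta\,\alpha^\vee,\e_2)$. It acts on $(x,t)$ by the same formulas. We write $s_i$ for the simple reflections and $\bar w$ for the image of $w$ in the finite Weyl group.

Fix $i$. A {\it string} of a series in $q$ is the sum of its terms with exponents in one coset of $\bZ\alpha_i^\vee$. We call the series {\it $i$-rational} if each string is a monomial times a polynomial in $q_i^{\pm1}$ and $(1-q_i)^{-1}$. The reflection $s_i$ acts on such series string by string. For example, $V$ is $i$-rational and $s_i$-invariant, and all its strings are finite except the one of the zero coset.

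For $w$ in the affine Weyl group, set
$$\kappa_w(a):=\sum_{\beta>0,\ w\beta<0}\Phi'(\beta|_{\e_2=0})
-\lim_{\e_2\to0}\frac{F^\e(w(a,\e_2))-F^\e(a,\e_2)}{\e_2}\Big|_{\e_1=0}.$$
The limit exists because $F$, like $Z$, is invariant under the finite Weyl group. Since $\Phi'$ is odd, we have
\begin{equation}\label{coc}
\kappa_{vw}(a)=\kappa_v(\bar wa)+\kappa_w(a).
\end{equation}
If $w$ is the translation $(x,t)\mapsto(x+t\mu,t)$, with $\mu\in\Lambda$, then
\begin{equation}\label{trans}
t(a,\mu)+\kappa_w(a)=(\p\cF/\p a,\mu).
\end{equation}

\begin{proposition}\label{refl}
Each $S_k$ is $i$-rational, and
$$S(s_i(x,t),\bar s_ia)=S((x,t),a)+\kappa_{s_i}(a).$$
\end{proposition}

We postpone its proof to the end of the section.

\medskip
\noindent{\it Proof of Theorem \ref{second}}(b).
By (\ref{exp}) and Theorem \ref{bfg}(b), the torus $(\ker\lambda)^\circ$ fixes only the vertex of $\oP_d$, unless $\lambda$ is proportional to $\e_1$, $\e_2$ or some $\beta+j\e_1$. By $(*)$ and Proposition \ref{uniq}(b), the coefficients of $S_k$ therefore have poles only on the root hyperplanes. They are homogeneous of degree $1-2k$ in $a$, with poles of order at most $2k-1$. So they all lie in one finite dimensional space $\mathcal E$ of rational functions of $a$.

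For every non-zero $\xi\in\ft$, multiplication by $(a,\xi)$ is injective on $\mathcal E$. By the Nullstellensatz, the ideal of maximal minors of this map contains all monomials in $\xi$ of some degree $N_k$. Hence:
\begin{itemize}
\item[$(**)$] every $x$-derivative of $S_k$ of order $N_k$ is obtained from $(a,\nabla)S_k$ by a matrix differential operator with constant coefficients.
\end{itemize}
Since $S_k$ has no terms with $\bar d=0$, equation (\ref{hj}) and induction show that $S_k$ converges on $\cT$ and that $F_k$ converges for $|Q|<1$.

Let $\cT_i\subset\Omega$ be the set where $|q^{\beta^\vee}|<1$ for all positive real $\beta\ne\alpha_i$. It consists of $\cT$, of $s_i\cT$, and of the wall between them with the set $q_i=1$ removed. Its slices at fixed $t$ are connected. The sum of the strings of $V$ converges normally on $\cT_i$. The same holds for $S_k$, by induction. Indeed, by (\ref{hj}) and $(**)$ it holds for the derivatives of order $N_k$, and we can integrate these starting from $\cT$. So Proposition \ref{refl} is an identity of holomorphic functions on $\cT_i$. In particular, the coefficients of $\kappa_{s_i}$, and then of all $\kappa_w$, converge.

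We define $S$ on the sets $w\cT_i$ by
\begin{equation}\label{ext}
S(w(x,t),\bar wa)=S((x,t),a)+\kappa_w(a).
\end{equation}
These definitions agree on overlaps, by (\ref{coc}) and because the group permutes the alcoves simply transitively. The sets $w\cT_i$ cover $\Omega$ outside a subset of real codimension $2$. By induction and $(**)$, the derivatives of $S_k$ of order $N_k$ extend across this subset. Hence so does $S_k$.

Set $\cS=(a,x)+S$. Properties (i) and (ii) hold on $\cT$, by (\ref{hj}) and the form of the series. They hold on $\Omega$ by continuation. Property (iii) follows from (\ref{ext}) and (\ref{trans}). Uniqueness is Proposition \ref{uniqhj}.
\hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{third}.}
Set $\tau'=-1/(r\tau)$ and $\sigma=\sqrt r\,\tau$. Let $\Lambda'$ be the coroot lattice of the dual group. Then $\Lambda/\sqrt r\subset\Lambda'^*$ and $\Lambda'/\sqrt r\subset\Lambda^*$, with finite index.

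For the dual group, the term of (\ref{pot}) attached to $\alpha$ is, up to a constant,
$$\frac r{c_\alpha}\,\wp\Big(\frac{\sqrt r}{c_\alpha}(x,\alpha^\vee);-\frac1{c_\alpha\tau}\Big)
=\sigma^2c_\alpha\,\wp\big((\sigma x,\alpha^\vee);c_\alpha\tau\big).$$
So $V^\vee(x,\tau')-\sigma^2V(\sigma x,\tau)$ does not depend on $x$. Hence the dual Hamiltonian is constant on the graph of the gradient of $\cS(\sigma x)$.

We may assume that $a$ is general. We have $a'=\sigma a+O(m^2)$. By (iii), the series $\cS(\sigma x)-(a',x)$ is $2\pi\ii\Lambda/\sqrt r$-periodic, and it vanishes at $m=0$. Proposition \ref{uniqhj} for the dual group shows that $\cS(\sigma x)$ and $\cS^\vee(x;a',\tau')$ differ by a constant.

Now translate $x$ by $2\pi\ii\tau'\mu'$, where $\mu'\in\Lambda'$. This translates $\sigma x$ by $-2\pi\ii\mu'/\sqrt r$. Comparing (ii) for $\cS$ with (iii) for $\cS^\vee$ gives
$$-\frac{2\pi\ii}{\sqrt r}(a,\mu')=\Big(\frac{\p\cF^\vee}{\p a}(a',\tau'),\mu'\Big).$$
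This is the assertion.
\hfill$\square$

\medskip
\noindent{\it Proof of Proposition \ref{refl}.}
We first take $m=N\e_1$, with $N$ a positive integer. For such couplings, even inverse square singularities produce no monodromy; this is the mechanism behind the Baker--Akhiezer functions of \cite{CV}. Give $a,\e_1,\e_2$ algebraically independent complex values, and set $A=\alpha_i(a,\e_2)/\e_1$.

\smallskip
\noindent{\it Claim 1.} The series $\Psi$ is $i$-rational.

Set $k_d=\frac12\alpha_i(\bar d,0)$. On each coset $\nu$ of $\bZ\alpha_i^\vee$ we have
$$\lambda_d=\e_1c_{\alpha_i}\big((k_d+A/2)^2+b_\nu\big),$$
where $b_\nu$ depends only on $\nu$. Define
$$y_\nu(u)=\sum_{d\in\nu}\Psi_de^{(k_d+A/2)u},\qquad v_\nu(u)=c_{\alpha_i}^{-1}\sum_{d\in\nu}V_de^{k_du}.$$
Then (\ref{rec}) becomes the triangular system
$$y_\nu''+b_\nu y_\nu-\frac{N(N+1)}{4\sinh^2(u/2)}\,y_\nu=N(N+1)\sum_{\nu'\ne0}v_{\nu'}\,y_{\nu-\nu'}.$$
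For $\nu'\neq0$, the function $v_{\nu'}$ is a finite sum of exponentials, and it is even because $V$ is $s_i$-invariant.

In the variable $q_i=e^u$, the system has regular singularities at $0$, $1$ and $\infty$, and no others. At $u=0$ the exponents are $-N$ and $N+1$, which have different parities. So if the right side lies in
$$u^{-N}\bC\{u^2\}+u^{N+1}\bC\{u^2\},$$
then every solution lies in this space. The space is stable under multiplication by the $v_{\nu'}$. By induction, every $y_\nu$ is meromorphic at $u=0$. So each string of $\Psi$, as a function of $q_i$, is single valued and has moderate growth. It is therefore rational.

\smallskip
\noindent{\it Claim 2.} If $s_i$ acts on both $(x,t)$ and $(a,\e_2)$, then
$$s_i\Psi=C\,\Psi,\qquad C=\prod_{j=1}^N\frac{A+j}{A-j}.$$

Equation (\ref{cm}) is invariant under $s_i$. So $s_i\Psi$, expanded at $q_i=0$, is again a solution. By Proposition \ref{uniq}(a) it is a constant multiple of $\Psi$. The string of $\Psi$ for the zero coset is the hypergeometric polynomial
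$${}_2F_1\big(-N,N+1;1+A;q_i/(q_i-1)\big).$$
The constant is its value at $q_i=\infty$, with $A$ replaced by $-A$. By the Chu--Vandermonde identity, this value is $C$.

\smallskip
Now let $m$ be a variable again, and expand all coefficients for large $a$ into homogeneous rational functions of $a$. By (\ref{rec}), the coefficient $\Psi_d$ is a sum over chains $0=d^0<\cdots<d^s=d$, each with denominator $\e_1^s\lambda_{d^1}\cdots\lambda_{d^s}$. Since $V$ has no terms in $\bZ\delta$, no two consecutive members of a chain lie in $\bZ\delta$. So a chain of length $s$ has degree at most $-s/2$ in $a$.

Each homogeneous component of $\Psi$ is therefore a polynomial in $m$ whose degree is bounded independently of $d$. The components of
$$\log C=\sum_{k\ \rm odd}\frac2{kA^k}\sum_{j=1}^Nj^k$$
are also polynomials in $N=m/\e_1$. By interpolation, Claims 1 and 2 hold for the homogeneous components, for all $m$. Taking logarithms, we find that the components of $S^\e$ are $i$-rational, and that
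$$s_iS^\e-S^\e=\e_1\log C-\frac{s_iF^\e-F^\e}{\e_2}.$$
At $\e_1=0$, the first term on the right becomes $\Phi'(\alpha_i)$. Finally let $\e_2\to0$. The homogeneous components of $S^\e$ become the $m^{2k}S_k$, and the proposition follows.
\hfill$\square$

\section{The first terms of the partition function: an example}

Take $G=Sp_4$. Then $\Lambda=\bZ^2$, $(a,a)=2a_1^2+2a_2^2$, and
$$\alpha_0=\e_2-2a_1,\qquad \alpha_1=a_1-a_2,\qquad \alpha_2=2a_2,\qquad Q=q_0q_1q_2.$$
The terms of $V$ whose monomials divide $Q$ are
$$q_0+2q_1+q_2+q_0q_1+q_1q_2.$$
Set $g=m(m+\e_1)$ and $u_j=1/(\e_1^2-4a_j^2)$. The recursion (\ref{rec}) gives
\begin{equation}\label{ex}
\e_1\e_2\Psi_\delta\big|_{\e_2=0}=2g^2(u_1+u_2)+8g^3u_1u_2.
\end{equation}

On the other hand, $M_1=\bC^2\times(\bC^4\setminus0)/\pm1$. The weights of $\bC^4$ are $e\pm a_1$ and $e\pm a_2$, where $e=(\e_1+\e_2)/2$. Directly from the definition,
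$$Z_1=\frac{(m+\e_1)(m+\e_2)}{2\e_1\e_2}\bigg(\prod_{j=1}^2\frac{(m+e)^2-a_j^2}{e^2-a_j^2}-1\bigg).$$
At $\e_2=0$ we obtain
$$\e_1\e_2Z_1=\frac g2\big((1+4gu_1)(1+4gu_2)-1\big).$$
This equals (\ref{ex}), as Proposition \ref{reg} requires.

For arbitrary $G$, equation (\ref{hj}) with $k=2$ gives the first correction for all instanton numbers at once:
$$\cF=\frac t2(a,a)+m^2\sum_{\alpha>0}\log\alpha(a)-\frac{m^4}{12}\sum_{\alpha>0}\frac{E_2(c_\alpha\tau)}{\alpha(a)^2}+O(m^6).$$
At this order, Theorem \ref{third} amounts to the transformation law of $E_2$.

\end{document}
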